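\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,mathtools,cite,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\dg}{\rightsquigarrow}
\newcommand{\KE}{K{\"a}hler--Einstein}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
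\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[K{\"a}hler--Einstein metrics in families of del Pezzo surfaces]{On the Existence of K{\"a}hler--Einstein Metrics in Families of Orbifold del Pezzo Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the existence of a \KE\ metric on a del Pezzo surface with quotient singularities is invariant under equisingular deformation. So are K-semistability, K-stability, and the number $\min\{\delta,3/2\}$, where $\delta$ is the stability threshold. The constant $3/2$ is sharp. There is no restriction on the singularities or on the degree.

We then give two criteria for stability. If a surface has no toric degeneration, its K-stability is decided by finitely many exceptional divisors. If it is a locally $\QQ$-Gorenstein-rigid deformation of a toric surface, its stability is decided by the barycentres of the duals of the Fano polygons in its family. In particular, if one of these polygons is symmetric, then every such surface in the family is \KE.
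\end{abstract}
\maketitle

\section{Introduction}
The Fanosearch programme aims to organise Fano varieties by their toric degenerations. Its two-dimensional form~\cite{ACC} concerns del Pezzo surfaces with quotient singularities, of which there are infinitely many families. A Fano polygon $P$ determines a toric del Pezzo surface $X_P$. A general $\QQ$-Gorenstein (qG) deformation of $X_P$ is \emph{locally qG-rigid}, i.e.\ none of its singular points can be deformed further. Mutation-equivalent polygons lead to the same family of surfaces~\cite{Ilten,ACC}.

One would like to know which of these surfaces carry an orbifold \KE\ metric or, equivalently, are K-polystable. The toric surface $X_P$ does so exactly when the dual polygon $P^*$ has barycentre zero~\cite{WZ,BB}, and $P$ is then called \emph{\KE}. Hall~\cite{Hall} studied how these polygons sit inside mutation-equivalence classes, and showed that a class contains at most one polygon which is symmetric or a \KE\ triangle. A \KE\ polygon also gives information about the general deformation of $X_P$, by the openness of K-semistability; see~\cite{KP}. This method does not reach the special members of a family, nor the families which contain no \KE\ polygon.

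For smooth surfaces, the question is settled by the following theorem.
\begin{theorem}[\cite{Tian90}]\label{thm:tian}
A smooth del Pezzo surface is \KE\ if and only if it is not the blow-up of $\PP^2$ in one or two points.
\end{theorem}
\noindent
In particular, the answer depends only on the deformation family. For singular surfaces, the known results concern particular classes. These include the qG-smoothable surfaces~\cite{OSS}, surfaces with a torus action~\cite{IS,HHS}, and quasi-smooth weighted hypersurfaces~\cite{JK,Araujo,CPS,KVW}, for which a classification has appeared recently~\cite{Weighted}. Special members of a family have often needed separate arguments. Our main result says that they always behave like the general member.

Throughout, a \emph{del Pezzo surface} is a complex projective surface with quotient singularities and ample anticanonical divisor. A family is \emph{locally trivial}, or equisingular, if it is locally a product in the analytic topology. We write $\delta(X)$ for the stability threshold of $X$.

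\begin{theorem}\label{thm:main}
Let $\Xc\to S$ be a locally trivial family of del Pezzo surfaces over a connected variety.
\begin{itemize}
\item[(i)] The number $\min\{\delta(X_s),3/2\}$ does not depend on $s\in S$.
\item[(ii)] If one fibre is K-semistable, K-polystable, or K-stable, then so is every fibre.
\end{itemize}
In particular, either every fibre admits a \KE\ metric or none does.
\end{theorem}
\noindent
The constant $3/2$ cannot be increased (Example~\ref{eg:cubic}), and the statement is false for smooth Fano threefolds~\cite{Tian97}.

It remains to find out which alternative holds in a given family. By a \emph{toric degeneration} of $X$ we mean a qG-family over a curve with one fibre a toric del Pezzo surface and all other fibres isomorphic to $X$. If there is none, then only finitely many divisors have to be tested. Here $A_X$ is the log discrepancy and $S_X$ is the expected order of vanishing.

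\begin{theorem}\label{thm:finite}
Let $X$ be a del Pezzo surface with no toric degeneration; for instance, suppose that $X$ has a non-cyclic singular point or that $|-K_X|$ is empty. If $X$ is not K-stable, then $\delta(X)=A_X(F)/S_X(F)$ for one of the finitely many exceptional divisors $F$ over $X$ with $A_X(F)\le1$.
\end{theorem}

For the families of the Fanosearch programme, the answer is given by polygons. Let $[P]$ be the set of Fano polygons $Q$ such that $X_Q$ is qG-deformation-equivalent to $X_P$. Write $b_Q$ for the barycentre of $Q^*$. Let $\sigma_Q$ be the cone generated by the inner normals of those edges $E$ of $Q$ whose length $\ell_E$ and height $h_E$ satisfy $\ell_E\ge\max\{2,h_E\}$. If there is no such edge, then $\sigma_Q=\{0\}$.

\begin{theorem}\label{thm:polygons}
Let $X$ be a locally qG-rigid del Pezzo surface which is qG-deformation-equivalent to $X_P$. Then $X$ is K-semistable, K-polystable, or K-stable if and only if, for every $Q\in[P]$, the point $-b_Q$ lies in $\sigma_Q$, in its relative interior, or in its interior, respectively.
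\end{theorem}
\noindent
The set $[P]$ contains the mutation-equivalence class of $P$, and Conjecture~A of~\cite{ACC} asserts that the two coincide. This is known when $X$ is smooth or has only $\frac13(1,1)$ points~\cite{KNP}, and a proof in general is sketched by Corti, following Hacking~\cite{Corti}. We do not use it. When a \KE\ polygon is available, it decides the question on its own.

\begin{corollary}\label{cor:KE}
Let $X$ and $P$ be as in Theorem~\ref{thm:polygons}, and suppose that $P$ is \KE. Then $X$ is K-semistable, and $X$ is \KE\ if and only if $\sigma_P$ is a linear subspace. In particular, if $P$ is symmetric, then $X$ is \KE.
\end{corollary}

The proofs start from the theorem of Liu--Xu--Zhuang~\cite{LXZ} that, when $\delta(X)<3/2$, the threshold is computed by a degeneration of $X$ to a del Pezzo surface $Y$ with a $\Gm$-action. The new ingredient is a vanishing theorem for such $Y$: the group $H^1(Y,T_Y)$ has no negative weights. It forces the degeneration to follow $X$ along every equisingular deformation. We use the description of $\Gm$-surfaces and of their toric degenerations given by Ilten--S{\"u}{\ss}~\cite{IS}, and the Koszul complex of a vector field, as in Carrell--Lieberman~\cite{CL}. Degenerations of del Pezzo surfaces along log canonical places of a fixed anticanonical curve were studied by Peng~\cite{Peng}.

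The paper is organised as follows. In~\S\ref{sec:prelim} we collect what we need about K-stability, deformations, and $\Gm$-surfaces. The vanishing theorem is proved in~\S\ref{sec:vanishing}, and Theorem~\ref{thm:main} in~\S\ref{sec:invariance}. In~\S\ref{sec:criteria} we prove Theorems~\ref{thm:finite} and~\ref{thm:polygons} and Corollary~\ref{cor:KE}. We end with some examples in~\S\ref{sec:discussion}.

\section{Preliminaries}\label{sec:prelim}
A del Pezzo surface $Y$ is rational, and $H^1(Y,\Oc_Y)=H^1(Y,-K_Y)=0$ by Kawamata--Viehweg vanishing. All families and deformations are $\QQ$-Gorenstein.

\subsection{K-stability and special degenerations}
Our general reference is~\cite{Xu}. For a prime divisor $F$ over a del Pezzo surface $X$, set
\[
S_X(F)\coloneqq\frac1{K_X^2}\int_0^\infty\vol(-K_X-tF)\,dt,\qquad\text{so that}\qquad \delta(X)=\inf_F\frac{A_X(F)}{S_X(F)}.
\]

Suppose that $\lambda$ is a non-trivial action of $\Gm$ on a del Pezzo surface $Y$. A function, section, or cohomology class $\varphi$ has \emph{weight} $u$ if $\lambda(t)^*\varphi=t^u\varphi$. Sheaves always carry their natural linearisations. For a fixed point $y$, define $x(y)\in\QQ$ by requiring that the fibre of $-kK_Y$ at $y$ has weight $kx(y)$, for sufficiently divisible $k$. As $u$ runs over the weights of $H^0(Y,-kK_Y)$ and $k\to\infty$, the distribution of $u/k$ converges to the \emph{Duistermaat--Heckman measure}. We write $[x_-,x_+]$ for its support and $b=b(Y)$ for its barycentre, and we set
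\[
\theta(Y)\coloneqq\frac{-x_-}{b-x_-}.
\]
This number is unchanged if we replace $\lambda$ by the corresponding effective action.

We write $X\dg Y$ if $Y$, with its action, is the central fibre of a non-trivial special test configuration of $X$. Product configurations are allowed. Concretely, $Y=\lim_{t\to0}\lambda(t)^{-1}X$ in some pluri-anticanonical embedding, and the resulting family is $\QQ$-Gorenstein. When the action is effective, the degeneration is induced by a prime divisor $F$ over $X$, which is called \emph{special}. A non-zero section $\varphi$ of $-kK_X$ then has a non-zero leading term in $H^0(Y,-kK_Y)$, of weight $\ord_F\varphi-kA_X(F)$. Consequently
\begin{equation}\label{eq:AS}
A_X(F)=-x_-,\qquad S_X(F)=b-x_-,\qquad \delta(X)\le\theta(Y).
\end{equation}
The surface $X$ is K-semistable if $b(Y)\le0$ whenever $X\dg Y$. It is K-polystable if, in addition, equality implies $Y\cong X$, and K-stable if equality never occurs.

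\begin{theorem}\label{thm:known}
Let $X$ be a del Pezzo surface.
\begin{itemize}
\item[(i)] $X$ is K-semistable if and only if $\delta(X)\ge1$, and K-stable if and only if $\delta(X)>1$. It admits an orbifold \KE\ metric if and only if it is K-polystable \textup{\cite{Xu,LXZ,LT}}.
\item[(ii)] The function $\delta$ is lower semicontinuous in families over a normal base \textup{\cite{BL}}.
\item[(iii)] If $\delta(X)<3/2$, then $\delta(X)$ is computed by a special divisor. That is, $X\dg Y$ for some $Y$ with effective action and $\theta(Y)=\delta(X)$ \textup{\cite[Theorem~1.2, \S3, and Theorem~4.2]{LXZ}}.
\end{itemize}
\end{theorem}

\subsection{Deformations of del Pezzo surfaces}
A singular point $y\in Y$ is locally $\CC^2/\Gamma$, where $\Gamma$ acts freely away from the origin. Its index-one cover is $\CC^2/\Gamma_0$ with $\Gamma_0=\Gamma\cap\mathrm{SL}_2(\CC)$, and is smooth or Du Val. The qG-deformations of $y$ are the quotients of the $\Gamma/\Gamma_0$-equivariant deformations of this cover~\cite{Hacking}. Their miniversal base is smooth, and we denote its tangent space by $T^1_y$. Since $H^2(Y,T_Y)=0$~\cite[Proposition~3.1]{HP}, the qG-deformations of $Y$ are unobstructed, and their tangent space $T^1_Y$ fits into an exact sequence
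\begin{equation}\label{eq:T1}
0\to H^1(Y,T_Y)\to T^1_Y\to\bigoplus_yT^1_y\to0;
\end{equation}
compare~\cite[Lemma~6]{ACC}. The surface is locally qG-rigid if every $T^1_y$ vanishes.

\begin{lemma}\label{lem:local}
Let $y$ be a singular point of $Y$.
\begin{itemize}
\item[(i)] In the miniversal qG-deformation of $y$, only the central fibre has a singular point isomorphic to $y$.
\item[(ii)] If $\Gm$ acts on $Y$, then each weight of $T^1_y$ is a positive multiple of $x(y)$.
\end{itemize}
\end{lemma}
\begin{proof}
In the miniversal deformation of a Du Val singularity, the singular points of the non-central fibres have strictly smaller Milnor number. Applying this to the index-one covers gives (i).

For (ii), it is enough to treat the cover. A finite cover of $\Gm$ acts linearly on $\CC^2$ and commutes with $\Gamma$. If the coordinates have weights $\alpha$ and $\beta$, then $x(y)=-(\alpha+\beta)$. The first-order deformation $\Phi+\varepsilon g$ of a hypersurface $\Phi=0$ has weight $\operatorname{wt}g-\operatorname{wt}\Phi$. If $\Gamma_0$ is cyclic of order $n$, we diagonalise it together with the action. The cover is then $w_1w_2=w_3^n$, where $w_3$ has weight $-x(y)$, and $g=w_3^j$ gives the weight $(n-j)x(y)$ for $0\le j\le n-2$. Otherwise $\Gamma_0$ acts irreducibly, so $\alpha=\beta$. In the standard grading of a Du Val singularity, every monomial in a basis of the Tjurina algebra has smaller degree than $\Phi$. So all the weights are positive multiples of $-\alpha$.
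\end{proof}

\begin{definition}
Let $\{Y_w\}_{w\in B}$ be a deformation of $Y=Y_0$ over a small ball. Near a singular point $y$, it is induced by a map $\phi_y\colon B\to T^1_y$. We say that $y$ \emph{persists} at $w$ if $\phi_y(w)=0$.
\end{definition}
\noindent
By Lemma~\ref{lem:local}(i), this happens if and only if $Y_w$ has a singular point near $y$ which is isomorphic to $y$.

Suppose that $\Gm$ acts on $Y$ and that $B\subset T^1_Y$ is an $S^1$-invariant ball about the origin. We write $B_{\ge0}$ for the set of points of $B$ whose components all have non-negative weight, and we define $B_{>0}$, $B_0$, and $B_{\le0}$ in the same way. The following is standard.

\begin{lemma}\label{lem:slice}
Let $\Gm$ act non-trivially on $Y$. Over any sufficiently small such ball $B$, there is an $S^1$-equivariant miniversal family $\{Y_w\}$, versal at every point, with the following properties.
\begin{itemize}
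\item[(i)] If $w\in B_{\ge0}$ has weight-zero component $w_0$, then $Y_w\dg Y_{w_0}$, and $Y_{w_0}$ has the same Duistermaat--Heckman measure as $Y$.
\item[(ii)] If $X\dg Y$, then $X\cong Y_w$ for some $w\in B_{>0}$.
\item[(iii)] Every small $\Gm$-equivariant deformation of $Y$ is equivariantly isomorphic to $Y_w$ for some $w\in B_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Embed $Y$ in $\PP^n$ by a sufficiently divisible multiple $-rK_Y$. Let $H$ be the locally closed subscheme of the Hilbert scheme which parametrises qG-families of del Pezzo surfaces embedded by $-rK$. It is smooth, and its universal family is versal at every point. Let $\Gm$ act by $t\cdot[Z]=[\lambda(t)^{-1}Z]$. This scales a tangent vector of weight $u$ at $[Y]$ by $t^u$.

Choose coordinates near $[Y]$ in which $S^1$ acts linearly, and let $B$ be a ball in an invariant complement to the tangent space of the $\mathrm{PGL}_{n+1}$-orbit. If $w\in B_{\ge0}$, then $t\cdot w\to w_0$ as $t\to0$. The representations $H^0(Y_{w_0},-kK)$ are constant over the connected set $B_0$, so (i) follows.

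Let $\mathfrak m$ be an invariant complement to $\mathfrak{aut}(Y)$ in $\mathfrak{pgl}_{n+1}$. The map $(a,w)\mapsto\exp(a)\cdot w$ is an equivariant local isomorphism from $\mathfrak m\times B$ to $H$. A degeneration $X\dg Y$ gives an equivariant disc through $[Y]$, whose coordinates can only have positive weights. An equivariant deformation gives fixed points, whose coordinates have weight zero. This proves (ii) and (iii).
\end{proof}

We also need the local structure of K-moduli, which is Luna's slice theorem applied to the stack of K-semistable surfaces.
\begin{theorem}[\cite{LWX,ABHX,AHR}]\label{thm:luna}
Every K-semistable del Pezzo surface $X$ is either K-polystable or has a special degeneration to a K-polystable surface. Denote this K-polystable surface by $Y$. The group $G=\Aut(Y)$ is reductive. There is a miniversal family of K-semistable surfaces over a ball $B\subset T^1_Y$, versal at every point and equivariant for a maximal compact subgroup of $G$, such that $Y_w$ is K-polystable if and only if $G\cdot w$ is closed in $T^1_Y$. Moreover, $X\cong Y_w$ for points $w$ arbitrarily close to $0$.
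\end{theorem}

\subsection{Surfaces with a torus action}\label{subsec:Gm}
Let $\Gm$ act effectively on a del Pezzo surface $Y$. We recall the description of $Y$ from~\cite{OW,IS}, in the normalisation that we will use.

At a fixed point $y$ there are orbifold coordinates $z_1,z_2$ of rational weights $\alpha,\beta$, and $x(y)=-(\alpha+\beta)$. The points with $\alpha,\beta\ge0$ form the \emph{source}, and those with $\alpha,\beta\le0$ form the \emph{sink}. Each is a point or an irreducible curve. They have weights $x_-<0$ and $x_+>0$, respectively. If the source is a curve then $x_-=-1$, and if the sink is a curve then $x_+=1$. The remaining fixed points are \emph{hyperbolic}, i.e.\ $\alpha\beta<0$. They satisfy $x_-<x(y)<x_+$, because $-K_Y$ is ample.

Write $\CC(Y)=\CC(z,\tau)$, where $z$ is invariant and $\tau$ has weight $1$. We view $z$ as a rational map to $\PP^1$. An invariant irreducible curve $C$ which is not pointwise fixed is called \emph{vertical}. It is determined by a point $p\in\PP^1$ and coprime integers $a$ and $m\ge1$ such that
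\[
\ord_C\big(g(z)\tau^u\big)=m\ord_pg+au.
\]
We say that $C$ lies over $p$ with \emph{multiplicity} $m$, and that $Y$ has a \emph{multiple fibre} at $p$ if some curve over $p$ has $m\ge2$. Over every $p$ there is a vertical curve which meets the source. The map $z$ is regular at a hyperbolic point, and exactly two vertical curves pass through such a point. Set
\[
\psi_C(x)\coloneqq\frac{1+ax}{m}-1,\qquad\Psi_p(x)\coloneqq\min_{C\text{ over }p}\psi_C(x),\qquad f(x)\coloneqq2+\sum_{p\in\PP^1}\Psi_p(x).
\]
Almost all the $\Psi_p$ vanish identically.

A rational section of $-kK_Y$ of weight $u$ has the form $\varphi=\tau^u\,\eta\otimes(\tau\partial_\tau)^k$, where $\eta$ is a rational section of $-kK_{\PP^1}$. If $z$ is a local coordinate at $p$, then the form $\frac{dz}{z}\wedge\frac{d\tau}{\tau}$ has a simple pole along $C$. Hence
\begin{equation}\label{eq:order}
\ord_C\varphi=m(\ord_p\eta-k)+au+k=m\big(\ord_p\eta+k\psi_C(u/k)\big).
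\end{equation}
Similarly, $\varphi$ has order $k+u$ along a source curve and $k-u$ along a sink curve.

\begin{lemma}\label{lem:sections}
With this notation, the following hold.
\begin{itemize}
\item[(i)] For $x_-\le u/k\le x_+$, the part of $H^0(Y,-kK_Y)$ of weight $u$ is
\[
H^0\Big(\PP^1,\,-kK_{\PP^1}+\sum_p\lfloor k\Psi_p(u/k)\rfloor\,p\Big).
\]
\item[(ii)] If a vertical curve $C$ over $p$ contains a fixed point $y$, then $\psi_C(x(y))=\Psi_p(x(y))$.
\item[(iii)] The function $f$ is concave and is positive on $(x_-,x_+)$. The Duistermaat--Heckman measure is proportional to $f\,dx$ on $[x_-,x_+]$. We have $f(x_-)=0$ if and only if the source is a point, and likewise for the sink.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is immediate from~\eqref{eq:order}. For (ii), take a section of $-kK_Y$ of weight $kx(y)$ which does not vanish at $y$. It has order zero along $C$ and non-negative order along the other curves over $p$, so~\eqref{eq:order} gives the claim. The first two statements of (iii) follow from (i). For sufficiently divisible $k$, the sections of weight $kx_-$ are identified by restriction with the sections of $-kK_Y$ on the source. This gives the last statement.
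\end{proof}

\section{Constraints on destabilising surfaces}\label{sec:vanishing}
The aim of this section is the following vanishing theorem. We keep the notation of~\S\ref{subsec:Gm}.

\begin{theorem}\label{thm:vanishing}
Let $\Gm$ act effectively on a del Pezzo surface $Y$. If $H^1(Y,T_Y)$ has a negative weight, then $Y$ has three multiple fibres and $\theta(Y)\ge3/2$.
\end{theorem}

\subsection{Reduction to the fixed points}
Let $\Yc$ be the smooth orbifold underlying $Y$, let $\omega$ be its canonical bundle, and let $\Zc\subset\Yc$ be the fixed locus. We first express $H^1(Y,T_Y)=H^1(\Yc,T_\Yc)$ in terms of the restriction map
\[
\rho\colon H^0(Y,-K_Y)\to H^0(\Zc,\omega^{-1}|_\Zc).
\]

\begin{lemma}\label{lem:koszul}
There is an equivariant injection of $H^1(Y,T_Y)$ into the cokernel of $\rho$.
\end{lemma}
\begin{proof}
Let $\partial$ be the vector field generating the action, and let $\Fc$ be the union of the curves in $\Zc$. Near a fixed point, $\partial=\alpha z_1\partial_{z_1}+\beta z_2\partial_{z_2}$. From this we see that the sequence
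\[
0\to\Oc_\Yc(\Fc)\xrightarrow{\ \partial\ }T_\Yc\xrightarrow{\ \partial\wedge\ }I_\Zc\otimes\omega^{-1}\to0
\]
is exact. By Serre duality and adjunction, $H^1(\Fc,\Oc_\Fc(\Fc))$ is dual to $H^0(\Fc,\omega|_\Fc)$. This vanishes because $\omega^{-1}$ is ample. As $H^1(\Oc_\Yc)=0$, we get $H^1(\Oc_\Yc(\Fc))=0$. So $H^1(T_\Yc)$ injects into $H^1(I_\Zc\otimes\omega^{-1})$, which is the cokernel of $\rho$ because $H^1(\omega^{-1})=0$.
\end{proof}

For an integer $u$, write $L_u\coloneqq-K_{\PP^1}+\sum_p\lfloor\Psi_p(u)\rfloor\,p$.

\begin{lemma}\label{lem:fail}
Suppose that $\rho$ is not surjective in weight $u<0$. Then $u>x_-$, and there are distinct points $p_1,\dots,p_n\in\PP^1$, with $n\ge1$, such that:
\begin{itemize}
\item[(i)] $\Psi_{p_j}(u)$ is an integer, and $\Psi_{p_j}$ is not differentiable at $u$, for each $j$;
\item[(ii)] $\deg L_u\le n-2$.
\end{itemize}
\end{lemma}
\begin{proof}
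We first show that $\rho$ is surjective in weight $x_-$. The only fixed component of this weight is the source. Let $Y^+$ be the open set of points which flow to the source as $t\to0$; it is affine over the source. In charts along the source, $x_-$ is the lowest weight of a section of $\omega^{-1}$. So every section on the source extends uniquely to a section $\varphi$ of weight $x_-$ on $Y^+$. For each $p$, this section is regular along a curve over $p$ which meets the source. By Lemma~\ref{lem:sections}(ii) and~\eqref{eq:order}, it is then regular along all curves over $p$. Along a sink curve, it has order $1-x_->0$. Thus $\varphi$ is a global section.

So $x_-<u<0$, and the fixed points of weight $u$ are hyperbolic. Such a point contributes to the target of $\rho$ only if its local group acts trivially on $\omega$, i.e.\ only if it is Gorenstein. Let $y_1,\dots,y_n$ be the Gorenstein fixed points of weight $u$, and put $p_j=z(y_j)$.

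Near $y_j$, the sheaf $\Oc_Y(-K_Y)$ has a generator of weight $u$. It has order zero along the two vertical curves $C,C'$ through $y_j$. By~\eqref{eq:order} and Lemma~\ref{lem:sections}(ii), the number $\Psi_{p_j}(u)=\psi_C(u)=\psi_{C'}(u)$ is an integer. As $\psi_C\ne\psi_{C'}$, this proves (i).

A section of $-kK_Y$ of weight $ku$ is the $k$-th power of this generator times a function of $z$, and it vanishes at $y_j$ exactly when this function vanishes at $p_j$. For sufficiently divisible $k$, these sections separate the $y_j$, so the $p_j$ are distinct. For $k=1$, we find that $\rho$ is given in weight $u$ by evaluating $H^0(\PP^1,L_u)$ at $p_1,\dots,p_n$. This is surjective when $\deg L_u\ge n-1$, which proves (ii).
\end{proof}

\subsection{Constraints on three multiple fibres}
We need one arithmetic and one convex-geometric estimate.

\begin{lemma}\label{lem:platonic}
Choose a vertical curve $C_p$ over each $p\in\PP^1$, and write $2+\sum_p\psi_{C_p}(x)=\epsilon+\mu x$. Suppose that at least three of the $C_p$ have multiplicity greater than one. Then exactly three do, and $|\mu|\ge\epsilon>0$.
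\end{lemma}
\begin{proof}
Let $(a_p,m_p)$ be the pair attached to $C_p$. We have
\[
\epsilon=2-\sum_p\Big(1-\frac1{m_p}\Big)\ge f(0)>0,\qquad\mu=\sum_p\frac{a_p}{m_p}.
\]
So there are exactly three multiplicities greater than one, and they are $(2,2,m)$, $(2,3,3)$, $(2,3,4)$, or $(2,3,5)$. Recall that $a_p$ is coprime to $m_p$. In the first case, $\epsilon=1/m$ and $\mu\in a/m+\ZZ$ with $a$ coprime to $m$, so $|\mu|\ge\epsilon$. In the other cases $\epsilon$ is $1/6$, $1/12$, or $1/30$, so that $\mu\in\epsilon\ZZ$. Moreover $\mu\ne0$, since one of the three multiplicities is coprime to the other two.
\end{proof}
\noindent
In particular, $Y$ has at most three multiple fibres.

\begin{lemma}\label{lem:triangle}
Let $x_-<u<x_+$. Let $g\ge f$ be a decreasing affine function with $g(u)=f(u)$, and let $x_0$ be its zero. Then
\[
b\le\tfrac13(x_-+u+x_0).
\]
The inequality is strict unless $f$ is increasing on $[x_-,u]$.
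\end{lemma}
\begin{proof}
We have $x_+\le x_0$; replace $f$ by zero on $(x_+,x_0]$. Let $h$ be the function on $[x_-,x_0]$ which is affine on $[x_-,u]$, vanishes at $x_-$, and equals $g$ on $[u,x_0]$. The region under its graph is a triangle, so $h\,dx$ has barycentre $c=(x_-+u+x_0)/3$.

The ratio $f/h$ is non-increasing. On $(x_-,u]$, this holds because $f$ is concave and $f(x_-)\ge0$. On $[u,x_+]$, it holds because $g$ is decreasing while $g-f$ is convex, non-negative, and zero at $u$. With $\kappa=f(c)/h(c)$, we obtain
\[
\int(x-c)f\,dx=\int(x-c)(f-\kappa h)\,dx\le0.
\]
If equality holds then $f/h$ is constant, so $f$ is increasing on $[x_-,u]$.
\end{proof}

\subsection{The proof of the vanishing theorem}
\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $u$ be a negative weight of $H^1(Y,T_Y)$, so that $u\le-1$. By Lemma~\ref{lem:koszul}, we can take $p_1,\dots,p_n$ as in Lemma~\ref{lem:fail}. For each $p$, let $C_p$ be the curve such that $\psi_{C_p}=\Psi_p$ immediately to the right of $u$. Let $I$ be the set of $p$ for which $C_p$ has multiplicity $m_p\ge2$.

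Each $p_j$ belongs to $I$. Indeed, some $\psi_C$ with $C$ over $p_j$ agrees with $\psi_{C_{p_j}}$ at $u$ and has greater slope. Since $u<0$, it has a greater value at $0$. So $m_{p_j}$ exceeds the multiplicity of $C$.

The number $\Psi_p(u)$ is an integer if $p\notin I$ or if $p$ is one of the $p_j$. So at most $|I|-n$ of these numbers are not integers. As $f(u)>0$, we get
\[
n-2\ge\deg L_u\ge f(u)-(|I|-n)>n-|I|.
\]
Hence $|I|\ge3$, and $Y$ has three multiple fibres.

Now apply Lemma~\ref{lem:platonic} to $g(x)=2+\sum_p\psi_{C_p}(x)=\epsilon+\mu x$. We have $\epsilon+\mu u=f(u)>0$ and $u\le-1$, which rules out $\mu\ge\epsilon$. So $\mu\le-\epsilon$, and the zero $x_0$ of $g$ is at most $1$. Lemma~\ref{lem:triangle} gives
\[
b\le\tfrac13(x_-+u+x_0)\le\tfrac13x_-.
\]
Thus $b-x_-\le-\frac23x_-$, i.e.\ $\theta(Y)\ge3/2$.
\end{proof}

\section{The behaviour of K-stability under equisingular deformation}\label{sec:invariance}
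We now prove Theorem~\ref{thm:main}. The vanishing theorem enters through the next lemma, which describes the attracting locus of an action purely in terms of singularities.

\begin{lemma}\label{lem:persist}
Let $\Gm$ act on $Y$, and suppose that $H^1(Y,T_Y)$ has no negative weights. Let $\{Y_w\}$ be an $S^1$-equivariant miniversal family over a ball $B\subset T^1_Y$. After shrinking $B$, a point $w$ lies in $B_{\ge0}$ if and only if every singular point $y$ with $x(y)<0$ persists at $w$.
\end{lemma}
\begin{proof}
Let $V\subset B$ be the locus where all these points persist. By~\eqref{eq:T1}, the map $(\phi_y)_{x(y)<0}$ is a submersion at $0$. So $V$ is a submanifold, and $T_0V$ is the kernel of the surjection
\[
T^1_Y\to\bigoplus_{x(y)<0}T^1_y.
\]
By Lemma~\ref{lem:local}(ii), the target has only negative weights. The kernel is an extension of $\bigoplus_{x(y)\ge0}T^1_y$ by $H^1(Y,T_Y)$, so it has no negative weights. Hence $T_0V=(T^1_Y)_{\ge0}$.

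By Lemma~\ref{lem:local}(i), membership of $V$ is a condition on the singularities of the fibre, so $V$ is $S^1$-invariant. Near $0$, it is therefore the graph of an equivariant holomorphic map from $(T^1_Y)_{\ge0}$ to $(T^1_Y)_{<0}$. Such a map is zero, as one sees by comparing weights in its Taylor series.
\end{proof}

For the rest of this section, $\Xc\to S$ is a locally trivial family over a smooth connected curve, and $0\in S$ is an arbitrary point. Suppose that $X_0\cong Y_w$ for a family $\{Y_w\}$ which is versal at $w$. Near $0$, the family $\Xc$ is induced by a holomorphic map $s\mapsto w(s)$ with $w(0)=w$. We will use the following observation twice.
\begin{equation}\label{eq:constant}
\text{For $s$ near $0$, the same singular points of $Y$ persist at $w(s)$ as at $w$.}
\end{equation}
Indeed, a point which persists at $w$ continues to do so because $\Xc$ is locally trivial, and failure to persist is an open condition.

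\begin{proposition}\label{prop:delta}
For every $c<3/2$, the set of $s\in S$ with $\delta(X_s)\le c$ is open in the analytic topology.
\end{proposition}
\begin{proof}
Suppose that $\delta(X_0)\le c$. By Theorem~\ref{thm:known}(iii), we have $X_0\dg Y$ with $\theta(Y)\le c$. By Theorem~\ref{thm:vanishing}, the group $H^1(Y,T_Y)$ has no negative weights. Take the family of Lemma~\ref{lem:slice}, over a ball small enough for Lemma~\ref{lem:persist}. Then $X_0\cong Y_w$ with $w\in B_{>0}$. By Lemma~\ref{lem:persist} and~\eqref{eq:constant}, we have $w(s)\in B_{\ge0}$ for $s$ near $0$. Lemma~\ref{lem:slice}(i) and~\eqref{eq:AS} now give $\delta(X_s)\le\theta(Y)\le c$.
\end{proof}

To deal with K-polystability, we first describe how automorphisms act on deformations.

\begin{lemma}\label{lem:torus}
Let $Y$ be K-polystable, and let $G^0$ be the identity component of $\Aut(Y)$. Then $G^0$ acts trivially on $H^1(Y,T_Y)$, and its derived subgroup acts trivially on $T^1_Y$.
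\end{lemma}
\begin{proof}
Every non-trivial one-parameter subgroup $\lambda$ of $G^0$ has $b=0$, so $\theta=1$. Theorem~\ref{thm:vanishing}, applied to $\lambda$ and to $\lambda^{-1}$, shows that $\lambda$ acts trivially on $H^1(Y,T_Y)$. The group $G^0$ acts by a character on the fibre of $-kK_Y$ at a singular point $y$. So if $\lambda$ lies in the derived subgroup, then $x(y)=0$. In this case $\lambda$ acts trivially on $T^1_Y$, by Lemma~\ref{lem:local}(ii) and~\eqref{eq:T1}. A connected reductive group is generated by its one-parameter subgroups, so both claims follow.
\end{proof}

\begin{proposition}\label{prop:poly}
Suppose that $X_0$ is K-semistable. For $s$ near $0$, the surface $X_s$ is K-polystable if and only if $X_0$ is.
\end{proposition}
\begin{proof}
Take $Y$, $G$, and $B$ as in Theorem~\ref{thm:luna}. By Lemma~\ref{lem:torus}, the group $G^0$ acts on $T^1_Y$ through its central torus $T$. By the Hilbert--Mumford criterion, $Y_w$ fails to be K-polystable if and only if
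\[
w\in B_{\ge0}\setminus B_{\le0}\quad\text{for some one-parameter subgroup $\lambda$ of $T$.}
\]
Only finitely many sets $B_{\ge0}$ and $B_{\le0}$ occur as $\lambda$ varies. After shrinking $B$, Lemma~\ref{lem:persist} describes each of them as the locus where certain singular points persist. Thus the K-polystability of $Y_w$ depends only on which points persist at $w$. Choose $w$ in this smaller ball with $X_0\cong Y_w$, and apply~\eqref{eq:constant}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Any two points of $S$ are joined by a chain of curves, so we may assume that $S$ is a smooth connected curve. For $c<3/2$, the set where $\delta(X_s)\le c$ is open by Proposition~\ref{prop:delta} and closed by Theorem~\ref{thm:known}(ii). So it is empty or all of $S$. This proves (i), and hence the statements about K-semistability and K-stability. If the fibres are K-semistable, then K-polystability is locally constant by Proposition~\ref{prop:poly}.
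\end{proof}

\section{Deciding K-stability}\label{sec:criteria}
In this section we prove the remaining results of the introduction. Both criteria come from sorting the surfaces $Y$ with $b(Y)\ge0$ by their number of multiple fibres.

We use the usual conventions for polygons. A Fano polygon $Q\subset N_\QQ$ has primitive vertices and contains the origin in its interior. Its dual is $Q^*=\{u\in M_\QQ:\langle u,v\rangle\ge-1\text{ for all }v\in Q\}$. It is symmetric if its automorphism group fixes only the origin. A primitive vector $\xi\in N$ gives an effective action on $X_Q$ with at most two multiple fibres. Its Duistermaat--Heckman measure is the image under $\xi$ of the uniform measure on $Q^*$, so $b=\langle b_Q,\xi\rangle$. An edge $E$ with primitive inner normal $n_E$ gives a fixed point $y_E$ with $x(y_E)=\langle n_E,\xi\rangle/h_E$. Finally, $T^1_{y_E}\ne0$ if and only if $\ell_E\ge\max\{2,h_E\}$; see~\cite{ACC}.

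\subsection{Two types of destabilising surface}
The first lemma is a case of the construction in~\cite[\S4]{IS}.

\begin{lemma}\label{lem:toric}
Let $\Gm$ act effectively on $Y$ with at most two multiple fibres. Then $Y$ has a $\Gm$-equivariant special degeneration to a toric del Pezzo surface $X_Q$, on which $\Gm$ acts through a primitive $\xi\in N$. In particular, $b(Y)=\langle b_Q,\xi\rangle$.
\end{lemma}
\begin{proof}
Choose $z$ so that there is no multiple fibre away from $0$ and $\infty$. Write a section of $-kK_Y$ of weight $u$ as $g(z)\tau^u(z\partial_z\wedge\tau\partial_\tau)^k$, and filter by $j=\ord_0g$. For $p\ne0,\infty$, the number $k\Psi_p(u/k)$ is an integer. So, by Lemma~\ref{lem:sections}(i), the pairs $(u,j)$ which occur are exactly the lattice points of $k\Delta$, where
\[
\Delta\coloneqq\Big\{(x,x'):x_-\le x\le x_+,\ \ -1-\Psi_0(x)\le x'\le1+\sum_{p\ne0}\Psi_p(x)\Big\}.
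\]
The associated graded ring is therefore the semigroup ring of the cone over $\Delta$. Each upper or lower edge of $\Delta$ lies on a line $ax\pm mx'=-1$ with $a$ and $m$ coprime. By Lemma~\ref{lem:sections}(iii), any vertical edge lies on $x=\pm1$. Hence $\Delta=Q^*$ for a Fano polygon $Q$, and we take $\xi=(1,0)$. The total space of the degeneration is normal with integral central fibre, and its polarisation is anticanonical away from that fibre. So it is $\QQ$-Gorenstein.
\end{proof}

\begin{lemma}\label{lem:three}
Let $\Gm$ act effectively on $Y$ with three multiple fibres, and suppose that $b\ge0$. Then the source is a point, $x_-\ge-1$, and $-K_Y$ has no non-zero section of weight zero.
\end{lemma}
\begin{proof}
The last claim holds because $\deg L_0=-1$. Let $g(x)=\epsilon+\mu x$ be the affine function which agrees with $f$ immediately to the left of $0$. It is obtained by choosing a curve of maximal multiplicity over each $p$, so Lemma~\ref{lem:platonic} applies.

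If $\mu\le-\epsilon$, then Lemma~\ref{lem:triangle} with $u=0$ gives $0\le b<(x_-+1)/3$. So $x_->-1$. If $\mu\ge\epsilon$, then $0\le f(x_-)\le\epsilon(1+x_-)$. So $x_-\ge-1$, and equality forces $f(x_-)=0$. In either case the source is not a curve, since a source curve has $x_-=-1$ and $f(x_-)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Deformations of cyclic quotient singularities are cyclic, and $h^0(-K)$ is constant in qG-families~\cite{ACC}. So a surface with a toric degeneration has cyclic singularities and $|-K_X|\ne\varnothing$. The set of divisors in the statement is finite by~\cite[Proposition~2.36]{KM}.

Suppose that $\delta(X)\le1$. Let $F$ be a special divisor computing $\delta(X)$, and let $X\dg Y$ be the induced degeneration, so that $b\ge0$. Suppose that $Y$ has at most two multiple fibres. By Lemma~\ref{lem:toric}, a toric surface then lies in the closure of the orbit of $X$ in the parameter space $H$ from the proof of Lemma~\ref{lem:slice}. This gives a toric degeneration, contrary to assumption.

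So Lemma~\ref{lem:three} applies, and $A_X(F)=-x_-\le1$. If $F$ were a curve on $X$, then the lowest weight space of $H^0(Y,-kK_Y)$ would be the image of the restriction of $H^0(X,-kK_X)$ to $F$. Its dimension would be unbounded, whereas the source is a point. Hence $F$ is exceptional.
\end{proof}

\subsection{The proof for Fano polygons}
Fix a Fano polygon $P$. Call a del Pezzo surface a \emph{member} of the family of $P$ if it is locally qG-rigid and qG-deformation-equivalent to $X_P$. A general small deformation of $X_Q$ is a member, for every $Q\in[P]$~\cite{ACC}.

For sufficiently divisible $r$, any two members lie in one connected component of $H$. This component is smooth, and hence irreducible. The locally qG-rigid surfaces form a Zariski open subset of it, over which the family is locally trivial. By Theorem~\ref{thm:main}, \emph{all members have the same stability properties}. We may therefore choose a convenient member at each step.

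Call a pair $(Q,\xi)$ \emph{admissible} if $Q\in[P]$ and $\xi\in N$ is primitive and non-negative on $\sigma_Q$. By Theorem~\ref{thm:vanishing}, applied to $\pm\xi$, the group $H^1(X_Q,T_{X_Q})$ has only weight zero. So Lemma~\ref{lem:persist} applies to both $\xi$ and $-\xi$. Moreover, by Lemma~\ref{lem:local}(ii), admissibility says exactly that $T^1_{X_Q}$ has no negative weights.

\begin{proposition}\label{prop:from}
For every admissible $(Q,\xi)$, some member $X$ has a degeneration $X\dg Y$ with $b(Y)=\langle b_Q,\xi\rangle$. If $\xi$ does not vanish on $\sigma_Q$, then $Y\not\cong X$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:slice} to $X_Q$. We have $B=B_{\ge0}$, so the fibre $X$ over a general point $w$ degenerates to the fibre $Y$ over $w_0$, and $b(Y)=\langle b_Q,\xi\rangle$. If $\xi$ does not vanish on $\sigma_Q$, then there is an edge $E$ with $T^1_{y_E}\ne0$ and $x(y_E)>0$. By Lemma~\ref{lem:persist} for $-\xi$, the point $y_E$ persists at $w_0$. So $Y$ is not locally qG-rigid.
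\end{proof}

The toric boundary of $X_P$ is log canonical. It deforms with $X_P$ because $H^1(X_P,-K_{X_P})=0$, and log canonicity is an open condition. So some member satisfies the hypothesis of the next proposition.

\begin{proposition}\label{prop:to}
Let $X$ be a member with a divisor $D\in|-K_X|$ such that $(X,D)$ is log canonical. Suppose that $X\dg Y$, with effective action and $b(Y)\ge0$. Then $b(Y)=\langle b_Q,\xi\rangle$ for some admissible $(Q,\xi)$. If $\xi$ vanishes on $\sigma_Q$, then $Y\cong X$.
\end{proposition}
\begin{proof}
We have $\theta(Y)\le1$, so Theorem~\ref{thm:vanishing} and Lemmas~\ref{lem:slice}(ii) and~\ref{lem:persist} apply. They show that every singular point of $Y$ of negative weight persists on $X$. Since $X$ is locally qG-rigid,
\begin{equation}\label{eq:rigid}
T^1_y=0\quad\text{for every singular point $y\in Y$ with $x(y)<0$.}
\end{equation}

Suppose towards a contradiction that $Y$ has three multiple fibres. Let $F$ be the divisor inducing the degeneration. The leading term of an equation of $D$ is a non-zero section of $-K_Y$, of integer weight $u=\ord_FD-A_X(F)\le0$. By Lemma~\ref{lem:three}, we must have $u=x_-=-1$, and the source is a point $y$. A non-zero section of weight $x_-$ does not vanish at $y$, so $y$ is Gorenstein. Its weights $\alpha,\beta>0$ satisfy $\alpha+\beta=1$. They are not integers, so $y$ is singular. Thus $y$ is a Du Val singularity, contradicting~\eqref{eq:rigid}.

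We can therefore take $(Q,\xi)$ as in Lemma~\ref{lem:toric}, and $Q\in[P]$. By Lemma~\ref{lem:slice}(iii), the surface $Y$ is the fibre over some $w\in B_0$ in the miniversal family of $X_Q$. By Lemma~\ref{lem:persist}, each singular point of $X_Q$ of negative weight persists along $B_0$. Its weight is constant there, so it is qG-rigid by~\eqref{eq:rigid}. Hence $(Q,\xi)$ is admissible.

If $\xi$ vanishes on $\sigma_Q$, then $T^1_{X_Q}$ has only weight zero. By versality at $w$, it surjects equivariantly onto $T^1_Y$, which therefore has only weight zero too. Lemma~\ref{lem:slice}(ii) now gives $X\cong Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygons}]
By Propositions~\ref{prop:from} and~\ref{prop:to}, the members are K-semistable if and only if $\langle b_Q,\xi\rangle\le0$ for all admissible $(Q,\xi)$. They are K-polystable if and only if, in addition, equality occurs only when $\xi$ vanishes on $\sigma_Q$. They are K-stable if and only if the inequality is always strict. By duality of rational cones, these are the three stated conditions.
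\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KE}]
Apply Theorem~\ref{thm:luna} to the K-polystable surface $Y=X_P$. For general $w$, the surface $Y_w$ is a K-semistable member. By Lemma~\ref{lem:torus}, the $G^0$-orbit of $w$ is its orbit under the two-dimensional torus of $X_P$. By Lemmas~\ref{lem:local}(ii) and~\ref{lem:torus}, the weights of this torus on $T^1_Y$ generate the cone $\sigma_P$. So the orbit of a general $w$ is closed if and only if $\sigma_P$ is a linear subspace. The conclusion passes to all members by Theorem~\ref{thm:main}.

If $P$ is symmetric, then $b_P$ and the sum of the primitive normals generating $\sigma_P$ are both fixed by $\Aut(P)$, so both vanish. Hence $P$ is \KE\ and $\sigma_P$ is a linear subspace.
\end{proof}

\section{Discussion of examples}\label{sec:discussion}
We begin by showing that the constant in Theorem~\ref{thm:main} is the best possible.

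\begin{example}\label{eg:cubic}
A smooth cubic surface has $\delta=3/2$ if it has an Eckardt point, and $\delta=27/17$ otherwise~\cite[Chapter~2]{Calabi}. So $\min\{\delta,c\}$ is not invariant for any $c>3/2$. This corresponds to equality in Theorem~\ref{thm:vanishing}. The blow-up of an Eckardt point induces a degeneration to $Y=\{X_0^2X_1+X_2^3+X_3^3=0\}\subset\PP^3$, with $x_-=-2$, $x_+=1$, and $b=-2/3$. There are three smooth hyperbolic points of weight $-1$, but only a two-dimensional space of anticanonical sections of that weight. So $\rho$ is not surjective in weight $-1$.
\end{example}

\begin{example}
The well-formed quasi-smooth del Pezzo complete intersections with given weights and degrees form a locally trivial family over a connected base. Hence one of them is \KE\ if and only if all of them are. For instance, Araujo~\cite{Araujo} constructed \KE\ metrics on the general hypersurface of degree $15$ in $\PP(1,3,5,7)$. The remaining quasi-smooth hypersurfaces were settled much later by Cheltsov--Park--Shramov~\cite{CPS}. Theorem~\ref{thm:main} deduces the second result from the first. In the same way, it reduces Theorem~\ref{thm:tian} to one surface in each of the ten families.
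\end{example}

A \KE\ polygon need not deform to a \KE\ surface which is locally qG-rigid.

\begin{example}
Consider the following two members of Hall's family of non-symmetric \KE\ hexagons~\cite[\S5.3]{Hall}:
\begin{align*}
P_{2,5}&=\conv\{(-10,-1),(-5,-2),(15,-2),(15,-1),(-5,3),(-10,3)\},\\
P_{4,5}&=\conv\{(-20,-3),(-15,-4),(35,-4),(35,-3),(-15,7),(-20,7)\}.
\end{align*}
The edges of $P_{2,5}$ have $(\ell_E,h_E)$ equal to $(1,15)$, $(20,2)$, $(1,15)$, $(4,10)$, $(5,3)$, $(4,10)$. So the cone $\sigma_{P_{2,5}}$ is generated by the normals to the two horizontal edges, and is a line. By Corollary~\ref{cor:KE}, every member of this family is \KE. For $P_{4,5}$ the pairs are $(1,35)$, $(50,4)$, $(1,35)$, $(10,20)$, $(5,7)$, $(10,20)$, and the cone is a ray. Every member of this family is K-semistable, and none is \KE.
\end{example}

\begin{remark}
Lemma~\ref{lem:platonic} uses the coprimality of $a$ and $m$, which can fail for orbifolds with non-trivial isotropy along a curve. We make no claim about such orbifolds, or about log del Pezzo pairs.
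\end{remark}

\end{document}
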